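\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bp}{\mathbf p}
\newcommand{\GN}{C_{\mathrm{GN}}}
\newcommand{\ind}{\mathbf 1}

\begin{document}
\title[Exact moment asymptotics for the Critical 2d SHF]{Exact asymptotics for the moments of the mass of shrinking balls under the Critical $2d$ Stochastic Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
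Let $X_\eps$ be the average of the Critical $2d$ Stochastic Heat Flow at time $t$ over a ball of radius $\eps$. For every complex $z$ we show that $(\log\frac1\eps)^{-z(z-1)/2}\,\E[X_\eps^z]$ converges, at the optimal rate, to an entire function which is positive on the real line. We also prove that $\log\E[X_\eps^h]=\binom h2\log\log\frac1\eps+\lambda_ht+O(h^3)$, uniformly in $\eps$ and in the integer $h$, where $-\lambda_h$ is the ground state energy of the $h$-body delta-Bose gas. Finally we show that $h^{-1}\log\lambda_h\to\kappa\approx\log8.567$, as predicted by Hammer and Son. It follows that the exponent $\binom h2$ breaks down at $h\sim\kappa^{-1}\log\log\log\frac1\eps$.
\end{abstract}
\maketitle

\section{Introduction}

The equation $\partial_tu=\frac12\Delta u+\beta\xi u$, with $\xi$ a space-time white noise, has no classical solution in two dimensions. Caravenna, Sun and Zygouras \cite{CSZ23a} proved that its lattice version, the directed polymer, has a scaling limit when $\beta$ tends to zero inside a critical window indexed by $\theta\in\R$. The limit $\mathscr Z^\theta_{s,u}(\dd x,\dd y)$ is the Critical $2d$ Stochastic Heat Flow (SHF). Its marginals are singular measures \cite{CSZ25}, and the moments of the mass of small balls quantify this singularity.

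We work with $Z:=2\mathscr Z^\theta$, whose mean is the heat kernel:
\[
\E Z_{s,u}(\dd x,\dd y)=p_{u-s}(y-x)\,\dd x\,\dd y,\qquad p_\tau(x):=\tfrac1{\pi\tau}e^{-|x|^2/\tau}.
\]
Write $Z_{s,u}(f,g)=\iint f(x)g(y)Z_{s,u}(\dd x,\dd y)$. Fix $\theta$, a time $t>0$, and a probability density $\varphi$ with $\varphi\le c_1p_{c_2}$ for some $c_1,c_2>0$. The main example is the uniform density on the unit ball. Set
\[
\varphi_\eps:=\eps^{-2}\varphi(\cdot/\eps),\qquad X_\eps:=Z_{0,t}(\varphi_\eps,1),\qquad L:=\log\tfrac1\eps .
\]
Liu and Zygouras \cite{LZ24} proved for balls that
\begin{equation}\label{LZ}
cL^{\binom h2}\le\E[X_\eps^h]\le L^{\binom h2+o(1)}\qquad\text{for every fixed integer }h\ge2 .
\end{equation}
They asked whether the correction is really present, whether the exponent extends to fractional moments, and how fast $h$ may grow before \eqref{LZ} fails. Fractional moments were studied in \cite{Hua26,BTZ26}, and Gu and Tsai \cite{GT26} proved a central limit theorem for $\log X_\eps$. The strongest estimate so far is that of Liu and Xie \cite{LX26}: for every real $r$, the ratio $\E[X_\eps^r]/L^{r(r-1)/2}$ stays between two positive constants. Our first result is that this ratio converges, and that it does so for complex orders too. We write $\binom z2=z(z-1)/2$.

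\begin{theorem}\label{thm:exact}
There is an entire function $\Psi=\Psi_{\theta,t}$, independent of $\varphi$ and strictly positive on $\R$, such that as $\eps\to0$
\[
\E[X_\eps^z]=L^{\binom z2}\big(\Psi(z)+O(1/L)\big),
\]
uniformly for $z$ in compact subsets of $\mathbb C$.
\end{theorem}

For real $z\ne0,1$ the error cannot be $o(1/L)$ for every $\varphi$, because dilating $\varphi$ shifts $L$ by a constant. In the language of \cite{FMN16}, the theorem says that $\log X_\eps$ converges mod-Gaussian on the whole plane. Taking $z$ imaginary gives the central limit theorem with the exact centring $-\frac12\log L$. We also obtain both tails with their prefactors.

\begin{corollary}\label{cor:tails}
For every real $r\ne0$,
\[
\mathbb P\big(X_\eps^r\ge L^{r(r-1/2)}\big)\sim\frac{\Psi(r)}{|r|\sqrt{2\pi\log L}}\,L^{-r^2/2}.
\]
\end{corollary}

We next let the order grow. The $h$-th moment of $Z$ is the semigroup $Q_\tau$ of the $h$-body delta-Bose gas. Define $\lambda_h$ by $\|Q_\tau\|_{L^2\to L^2}=e^{\lambda_h\tau}$, so that $-\lambda_h$ is the ground state energy.

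\begin{theorem}\label{thm:unif}
There is $C=C(\theta,t,\varphi)$ such that for all integers $h\ge2$ and all $\eps\le1/e$,
\[
\Big|\log\E[X_\eps^h]-\tbinom h2\log L-\lambda_ht\Big|\le Ch^3 .
\]
In particular, $\log\Psi(h)=\lambda_ht+O(h^3)$.
\end{theorem}

At a fixed scale, Ganguly and Nam \cite{GN25} proved the moment lower bound $\exp(e^{ch})$. Li and Wang \cite{LW26} proved the upper bound $\exp(e^{Ch\log h})$, together with $ch\le\log\lambda_h\le Ch\log h$. Rajeev \cite{Raj99} predicted that $\log\lambda_h$ grows linearly, and Hammer and Son \cite{HS04} predicted the slope; see also \cite{LW26}. We prove this prediction. Let $\GN$ be the best constant in the Gagliardo--Nirenberg inequality $\|f\|_4^4\le\GN\|f\|_2^2\|\nabla f\|_2^2$ on $\R^2$.

\begin{theorem}\label{thm:energy}
We have $\lim_{h\to\infty}h^{-1}\log\lambda_h=\kappa:=4\pi\GN\approx2.148$.
\end{theorem}

So at a fixed scale the $h$-th moment is $\exp(e^{(\kappa+o(1))h})$. Comparing $\lambda_h$ with $\log L$ in Theorem \ref{thm:unif} answers the last question of \cite{LZ24}.

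\begin{corollary}
Let $h_\eps:=\kappa^{-1}\log\log\log\frac1\eps$ and $\eta>0$. Uniformly over $2\le h\le(1-\eta)h_\eps$ we have $\E[X_\eps^h]=L^{\binom h2+o(1)}$. Uniformly over $h\ge(1+\eta)h_\eps$ we have $\log\E[X_\eps^h]\sim\lambda_ht\gg h^2\log L$.
\end{corollary}

We do not find a closed form for $\Psi$, and we do not prove the finer prediction $\lambda_{h+1}/\lambda_h\to e^\kappa$ of \cite{HS04}.

The proof of Theorem \ref{thm:exact} starts from the geometric time blocks of \cite{GT26}. We put the decoupling expansion of that paper in the form of a random renewal equation, and show that its solution forgets the past exponentially fast. Negative moments are supplied by \cite{LX26}. Theorem \ref{thm:energy} comes from a sharp bound on the operator that links consecutive collisions. The upper bound in Theorem \ref{thm:unif} uses an explicit supersolution with two- and three-body factors. The lower bound uses the Gaussian correlation inequality, as in \cite{CSZ23b,LZ24}.

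Section \ref{sec:aux} collects the inputs. Theorem \ref{thm:exact} is proved in Section \ref{sec:exact}, Theorem \ref{thm:energy} in Section \ref{sec:energy}, and Theorem \ref{thm:unif} in Sections \ref{sec:upper} and \ref{sec:lower}. Constants may always depend on $\theta,t,\varphi$. From Section \ref{sec:energy} on they do not depend on $h$.

\section{Auxiliary results on the flow and its moments}\label{sec:aux}

Let $\gamma$ be Euler's constant and $G_\theta(\tau):=\int_0^\infty e^{(\theta-\gamma)a}\tau^{a-1}\Gamma(a)^{-1}\dd a$. The function $\tau G_\theta(\tau)$ is increasing, and (see \cite{CSZ19,LZ24})
\begin{equation}\label{G}
\int_0^\infty e^{-\lambda\tau}G_\theta(\tau)\,\dd\tau=\frac1{\log\lambda-\theta+\gamma},\qquad
\int_0^uG_\theta=\frac1{\log\frac1u}+O\Big(\frac1{\log^2u}\Big),
\end{equation}
for $\lambda>e^{\theta-\gamma}$ and $u\to0$ respectively. Put $P_\tau=e^{\tau\Delta/4}$. For a pair $\alpha=\{i,j\}\subset\{1,\dots,h\}$, let $S_\alpha$ restrict a function on $\R^{2h}$ to $\{x_i=x_j\}\cong\R^{2h-2}$. Let $P^\alpha_\tau$ be the heat semigroup on that space, with kernel $p_{\tau/2}$ for the merged particle and $p_\tau$ for the others. Put $J^\alpha_\tau:=2\pi G_\theta(\tau)P^\alpha_\tau$. We use four known facts, stated in our normalisation.

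\smallskip\noindent\textbf{(F1)} \cite{CSZ23a,CM24,Tsa24} The flow is stationary in space and time, and independent over non-overlapping time intervals. For $r<s<u$ and $f,g\in C_c$,
\[
Z_{r,u}(f,g)=\lim_{\delta\to0}\iint Z_{r,s}(f,\dd y)\,p_\delta(y-y')\,Z_{s,u}(\dd y',g)\quad\text{in }L^2(\mathbb P).
\]

\noindent\textbf{(F2)} \cite{GQT21,CSZ23a} We have $\E\prod_{i=1}^hZ_{s,u}(f_i,g_i)=\langle\otimes f_i,Q_{u-s}\otimes g_i\rangle$, where $Q$ is the self-adjoint, strongly continuous semigroup on $L^2(\R^{2h})$ given by
\begin{equation}\label{diag}
Q_\tau=P_\tau+\sum_{m\ge1}\sum_{\alpha_1,\dots,\alpha_m}\int_{\tau_0+\dots+\tau_{2m}=\tau}
P_{\tau_0}S_{\alpha_1}^*J^{\alpha_1}_{\tau_1}S_{\alpha_1}P_{\tau_2}S^*_{\alpha_2}\cdots J^{\alpha_m}_{\tau_{2m-1}}S_{\alpha_m}P_{\tau_{2m}} .
\end{equation}
Here consecutive pairs are distinct. The terms of this sum are called diagrams.

\smallskip\noindent\textbf{(F3)} \cite{GQT21} Fix a smooth, radial, non-increasing probability density $V_1=j*j$ supported in the unit ball. For a suitable $\beta_\delta^2=2\pi/\log\frac1\delta+O(\log^{-2}\delta)$, put
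\[
V=\beta_\delta^2\delta^{-2}V_1(\cdot/\delta),\qquad \mathcal L=\tfrac14\Delta+\tfrac12\sum_{i<j}V(x_i-x_j).
\]
Then $e^{\tau\mathcal L}\to Q_\tau$ strongly on $L^2$ as $\delta\to0$.

\smallskip\noindent\textbf{(F4)} \cite{LX26}, based on \cite{Che23}. If $f\in C_c$ is a probability density and $X=Z_{s,u}(f,1)$, then $\E[X^{-r}]\le\E[X^2]^{r(r+1)/2}$ for all $r>0$. By $L^2(\mathbb P)$ approximation and Fatou's lemma, this extends to densities bounded by a multiple of a Gaussian.

\smallskip
By inclusion--exclusion, the moments of $Z-\E Z$ are given by the sum $\bar Q_\tau$ of the diagrams in which every particle collides. These have $m\ge\lceil h/2\rceil$. For $h=2$, \eqref{diag} gives
\begin{equation}\label{second}
\E\big[Z_{s,u}(p_s,1)^2\big]=1+\iint_{s<a<b<u}\frac{G_\theta(b-a)}a\,\dd a\,\dd b .
\end{equation}

Let $\bp_s=p_s^{\otimes h}$ and $H_s=L^2(\bp_s\,\dd x)$; the value of $h$ will be clear from the context. The operator $P_{u-s}:H_u\to H_s$ is a contraction that preserves means. For $h=1$ it has norm $\sqrt{s/u}$ on mean-zero functions, by Mehler's formula.

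\begin{proposition}\label{prop:weighted}
Let $0<s<u\le\min(es,2t)$ and $\ell=1+\log(2t/u)$. Then
\[
\|Q_{u-s}-P_{u-s}\|_{H_u\to H_s}\le C_h\ell^{-1},\qquad\|\bar Q_{u-s}\|_{H_u\to H_s}\le C_h\ell^{-\lceil h/2\rceil}.
\]
\end{proposition}

\begin{proof}
We adapt an argument of \cite{GQT21}. Fix a diagram and let $x_0,\dots,x_{2m+1}\in\R^{2h}$ be its successive configurations, a merged particle being listed twice. The $r$-th factor has kernel $c\tau_r^{-h}e^{-|x_{r+1}-x_r|^2/\tau_r}$, multiplied by $\tau_rG_\theta(\tau_r)$ if $r$ is odd. Passing to unweighted spaces multiplies the kernel by $(\bp_s(x_0)/\bp_u(x_{2m+1}))^{1/2}$. By Cauchy--Schwarz,
\[
\frac{|x_{2m+1}|^2}u\le\frac{|x_0|^2}s+\sum_r\frac{|x_{r+1}-x_r|^2}{\tau_r}.
\]
So, up to a constant, the weights are absorbed by halving every Gaussian exponent. The new factors $k_r(\tau)$ are constant multiples of $P_{2\tau}S_\alpha^*$, $G_\theta(\tau)P^\alpha_{2\tau}$, $S_\alpha P_{2\tau}S^*_{\alpha'}$ or $S_\alpha P_{2\tau}$. In each case the kernel of $\tau^hk_r(\tau)$ increases with $\tau$.

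Let $d=u-s$. Some $\tau_r$ is at least $d/(2m+1)$, and for this $r$ we have $k_r(\tau_r)\le(4m+2)^hd^{-1}\int_d^{2d}k_r$ pointwise. We integrate the other times freely. At a total cost $e^{3\Lambda}$ we may insert $e^{-\Lambda\tau/d}$ in every odd factor.

Since $\|S_\alpha P_{2\tau}\|\le C\tau^{-1/2}$, the two end factors together contribute $Cd$. The operators $\int_0^\infty S_\alpha P_{2\tau}S_{\alpha'}^*\dd\tau$ with $\alpha\ne\alpha'$ are bounded on $L^2$ (see \cite{DFT94}, or Proposition \ref{prop:A} below). By \eqref{G}, the diagram therefore has norm at most
\[
e^{3\Lambda}C_h^m\big(\log(\Lambda/u)-\theta+\gamma\big)^{-m},
\]
with $C_h$ independent of $\Lambda$. There are at most $h^{2m}$ diagrams of length $m$. Fix $\Lambda$ large and sum over $m\ge1$, or over $m\ge\lceil h/2\rceil$.
\end{proof}

By the semigroup property, $Q_{u-s}:H_u\to H_s$ is bounded for all $0<s<u\le2t$. Hence
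\[
T_{s,u}(f,g):=Z_{s,u}(fp_s,g),\qquad f\in H_s,\ g\in H_u,
\]
has all moments, and $\E\prod_iT_{s,u}(f_i,g_i)=\langle\otimes f_i,Q_{u-s}\otimes g_i\rangle_{H_s}$.

\begin{lemma}\label{lem:product}
Let $0<r<s<u\le2t$ and let $(e_n)$ be an orthonormal basis of $H_s$. Then $T_{r,u}(f,g)=\sum_nT_{r,s}(f,e_n)T_{s,u}(e_n,g)$, with convergence of all moments of the remainder to zero.
\end{lemma}

\begin{proof}
Let $\Pi_I$ project onto the span of $(e_n)_{n\in I}$. The $h$-th moment of the sum over $I$ is $\langle f^{\otimes h},Q_{s-r}\Pi_I^{\otimes h}Q_{u-s}g^{\otimes h}\rangle$. So the series converges in every $L^h(\mathbb P)$ to some $Y$, and $\E Y^2=\E T_{r,u}(f,g)^2$. Moreover
\[
\E\big[T_{r,u}(f,g)T_{r,s}(f,e)T_{s,u}(e,g)\big]=\big\langle f^{\otimes2},Q_{s-r}(\mathrm{Id}\otimes|e\rangle\langle e|)Q_{u-s}g^{\otimes2}\big\rangle .
\]
For $f,g,e\in C_c$ this follows from (F1) and (F2), and in general by continuity. Summing over $e=e_n$ gives $\E[T_{r,u}(f,g)Y]=\E Y^2$. Hence $\E(T_{r,u}(f,g)-Y)^2=0$.
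\end{proof}

\section{Exact asymptotics}\label{sec:exact}

Put $t_k=te^{-k}$ and, for $j\le k$,
\[
W_{j,k}:=Z_{t_k,t_j}(p_{t_k},1),\qquad W_{k,k}:=1,\qquad W_k:=W_{0,k}.
\]
Let $\cF_{j,k}$ be generated by the flow on $[t_k,t_j]$. Define
\[
a_k:=\E[W_k^z],\qquad a_k^*:=\max_{k/2\le j<k}|a_j| .
\]
All estimates in this section are uniform for $z$ in a compact set. The main one is the following.

\begin{proposition}\label{prop:rec}
For every $N$,
\begin{equation}\label{rec}
a_k=\Big(1+\frac1k\binom z2\Big)a_{k-1}+O\big(k^{-2}a_k^*+k^{-N}\big).
\end{equation}
Moreover, if $k$ is the largest integer with $t_k\ge c_2\eps^2$, then
\begin{equation}\label{last}
\E[X_\eps^z]=a_k+O\big(k^{-1}a_k^*+k^{-N}\big).
\end{equation}
\end{proposition}

Proposition \ref{prop:weighted} gives $\E W_{i,j}^h\le\prod_{l\le j}(1+C_h/l)$. Together with (F4), this shows that for every real $r$,
\begin{equation}\label{apriori}
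\E[W_{i,j}^r]\le C_rk^{C_r}\qquad(i\le j\le k).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
The entire functions $\Psi_k(z):=k^{-\binom z2}a_k$ satisfy, by \eqref{rec},
\begin{equation}\label{incr}
|\Psi_k-\Psi_{k-1}|\le Ck^{-2}\max_{k/2\le j<k}|\Psi_j|+Ck^{-N}
\end{equation}
for every $N$. Since $\sum k^{-2}<\infty$, they are locally bounded, and $\Psi_k=\Psi_\infty+O(1/k)$ for an entire $\Psi_\infty$. In \eqref{last} we have $k=2L+O(1)$. This gives the asymptotics, with $\Psi=2^{\binom z2}\Psi_\infty$.

Suppose that $\Psi_\infty(r)=0$ for some real $r$. Summing \eqref{incr} from $k+1$ to infinity improves any bound $\Psi_k(r)=O(k^{-n})$ to $O(k^{-n-1})$. So $\E W_k^r$ decays faster than every power of $k$. This contradicts \eqref{apriori}, because $\E[W_k^r]\,\E[W_k^{-r}]\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tails}]
Let $\E_r$ be the expectation tilted by $X_\eps^r$, and put $\Sigma=\log X_\eps-(r-\frac12)\log L$. By Theorem \ref{thm:exact}, $L^{y^2/2}\E_re^{iy\Sigma}\to\Psi(r+iy)/\Psi(r)$, locally uniformly in $y\in\R$. By Fourier inversion,
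\[
\sqrt{2\pi\log L}\;\E_r\,g(\Sigma)\to\int g
\]
for continuous integrable $g$ with compactly supported Fourier transform, and the left side is bounded over all translates of $g$. The standard sandwich argument for local limit theorems \cite[Chapter 10]{Bre68} extends this to $g(x)=e^{-rx}\ind_{\{rx\ge0\}}$. For this $g$, the probability in question equals $\E[X_\eps^r]\,L^{-r(r-1/2)}\,\E_r\,g(\Sigma)$.
\end{proof}

\subsection{A renewal equation}
Write $T_k=T_{t_k,t_{k-1}}$, and let $Q_{[k]}$ and $\bar Q_{[k]}$ be the corresponding moment operators. In each $H_{t_k}$ choose an orthonormal basis $(e_n)_{n\ge0}$ with $e_0=1$. For $f\in H_{t_k}$ define
\[
K_{k-1,k}(f):=T_k(f,1),\qquad K_{j,k}(f):=\sum_{n\ge1}T_k(f,e_n)K_{j,k-1}(e_n)\quad(j\le k-2).
\]
These variables are $\cF_{j,k}$-measurable. Let $\Pi$ be the $h$-th tensor power of the projection onto mean-zero functions. By induction, as in Lemma \ref{lem:product}, the series converge in every $L^h(\mathbb P)$ and
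\begin{equation}\label{Kmom}
\E\prod_{i=1}^hK_{j,k}(f_i)=\big\langle\otimes f_i,\;Q_{[k]}\Pi Q_{[k-1]}\cdots\Pi Q_{[j+1]}1\big\rangle .
\end{equation}
Applying Lemma \ref{lem:product} at time $t_{k-1}$ and separating the term $n=0$ gives, by induction on $k$,
\begin{equation}\label{renewal0}
T_{t_k,t_i}(f,1)=\sum_{j=i}^{k-1}W_{i,j}K_{j,k}(f).
\end{equation}
Set $\eta_{k-1,k}=\xi_k:=T_k(1,1)-1$, and $\eta_{j,k}:=K_{j,k}(1)$ for $j\le k-2$. Then
\begin{equation}\label{renewal}
W_{i,k}-W_{i,k-1}=\sum_{j=i}^{k-1}\eta_{j,k}W_{i,j}.
\end{equation}
Since $\E T_k(1,e_n)=0$ for $n\ge1$, the sequence $(W_k)$ is a martingale for $(\cF_{0,k})$.

We write $U=\cO(u)$ if $\|U\|_{L^n(\mathbb P)}\le C_nu$ for every $n$, uniformly in all indices. We write $U\approx U'$ if $U-U'=\cO(k^{-N})$ for every $N$.

\begin{lemma}\label{lem:coef}
\begin{enumerate}
\item If $f$ has mean zero and bounded norm, then for $j<k$ the variable $K_{j,k}(f)$ is centred and is $\cO(k^{-1/2}(2/3)^{k-j})$.
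\item For $j\le k-2$ we have $\eta_{j,k}=\cO(k^{-1}(2/3)^{k-j})$ and $\E[\xi_k\eta_{j,k}]=0$.
\item We have $\xi_k=\cO(k^{-1/2})$, $\E\xi_k^2=k^{-1}+O(k^{-2})$ and $\E\xi_k^3=O(k^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We estimate \eqref{Kmom} for even $h$ by Proposition \ref{prop:weighted}. First, $\|\Pi Q_{[l]}\Pi\|\le e^{-h/2}+C_h/l$, and $e^{-1/2}<2/3$. Next, $T_{j+1}(e_n,1)$ is centred for $n\ge1$. So $\Pi Q_{[j+1]}1=\Pi\bar Q_{[j+1]}1$, which has norm $O((j+1)^{-h/2})$. Since $(j+1)^{-1}\le(k-j)/k$, this gives the bound in (1). The centring is \eqref{Kmom} with $h=1$.

If $f=1$, then $T_k(1,e_n)$ is centred as well. We may then replace $Q_{[k]}$ by $\bar Q_{[k]}$, which gains a factor $k^{-h/2}$ and gives the bound in (2). By independence and (1),
\[
\E[\xi_k\eta_{j,k}]=\sum_{n\ge1}\E[\xi_kT_k(1,e_n)]\,\E K_{j,k-1}(e_n)=0 .
\]
In (3), the first and third claims are the bound on $\bar Q$. By \eqref{second},
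\[
\E\xi_k^2=\int_{1/e}^1\Big(\int_0^{t_{k-1}(1-v)}G_\theta\Big)\frac{\dd v}v .
\]
By \eqref{G}, the inner integral is $k^{-1}+O(k^{-2}(1+|\log(1-v)|))$.
\end{proof}

\subsection{Loss of memory}
From now on $m:=\lceil\log^2k\rceil$.

\begin{lemma}\label{lem:memory}
Fix $c>0$. For $k-cm\le j\le l\le k$,
\[
(W_l/W_j)^z=1+\cO\big((l-j)k^{-1/2}\big),\qquad(W_l/W_j)^z\approx(W_{j-m,l}/W_{j-m,j})^z .
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that
\begin{itemize}
\item $|\eta_{j,l}|\le k^{-1/3}(2/3)^{l-j}$ whenever $j<l$ and $k/4\le l\le k$, and
\item $|\log W_{i,j}|\le\sqrt k$ whenever $i\le j\le k$.
\end{itemize}
By Lemma \ref{lem:coef}, \eqref{apriori} and Markov's inequality, $\mathbb P(\mathcal E^c)=O(k^{-N})$ for every $N$. By \eqref{apriori} and H\"older's inequality we may therefore work on $\mathcal E$, with $k$ large. We claim that
\begin{equation}\label{harnack}
W_{i,j}\le(6/5)^{l-j}W_{i,l}\qquad(i\le j\le l,\ k/3\le l\le k).
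\end{equation}
Let $j_*$ maximise $(5/6)^{l-j}W_{i,j}$ over $i\le j\le l$. The second property of $\mathcal E$ forces $l-j_*\le C\sqrt k$. If $j_*<l$, then \eqref{renewal} and maximality give $|W_{i,j_*+1}-W_{i,j_*}|\le Ck^{-1/3}W_{i,j_*}$. So $W_{i,j_*+1}>\frac56W_{i,j_*}$, which contradicts maximality. This proves \eqref{harnack}.

Put $Y_{i,l}=W_{i,l}/W_{i,l-1}-1$. For $l\ge k/2$, \eqref{renewal} and \eqref{harnack} give
\[
|Y_{i,l}|\le\sum_{j<l}(6/5)^{l-j}|\eta_{j,l}| .
\]
The right side is $\cO(k^{-1/2})$, and on $\mathcal E$ it is at most $Ck^{-1/3}$. The first assertion follows.

For the second, fix $i\ge k/2$ and put $d_l=\log(1+Y_{0,l})-\log(1+Y_{i,l})$ for $l>i$. By \eqref{harnack}, for $i\le j<l$,
\[
\Big|\frac{W_j}{W_{l-1}}-\frac{W_{i,j}}{W_{i,l-1}}\Big|\le(6/5)^{l-j}\sum_{j<n<l}|d_n| .
\]
Subtracting the two instances of \eqref{renewal} gives
\[
|d_l|\le Ck^{-1/3}\Big((4/5)^{l-i}+\sum_{i<n<l}(4/5)^{l-n}|d_n|\Big).
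\]
By induction, $|d_l|\le(9/10)^{l-i}$. It remains to sum the $d_n$ with $n>i+m$, since $(9/10)^m$ is smaller than every power of $1/k$.
\end{proof}

Call $U=\cO(1)$ \emph{local} if $U\approx U'$ for some $\cF_{k-cm,k}$-measurable $U'$, with $c$ a fixed integer. The ratios in Lemma \ref{lem:memory} are local. For complex $z$ the quantity $\E|W_k^z|$ can be much larger than $|a_k|$, so we need the next lemma. Its proof is in the spirit of Heinrich's method for $m$-dependent variables \cite{Hei82}.

\begin{lemma}\label{lem:dec}
If $U=\cO(k^{-b})$ is local and $l\in\{k-1,k\}$, then $\E[W_l^zU]=O(k^{-b}a_k^*+k^{-N})$ for every $N$.
\end{lemma}

\begin{proof}
Put $k_r=k-(c+r)m$ and
\[
U_0=U\,(W_l/W_{k_0})^z,\qquad U_{r+1}=U_r\big((W_{k_r}/W_{k_{r+1}})^z-1\big).
\]
By Lemma \ref{lem:memory}, $U_r=\cO(k^{-b}(mk^{-1/2})^r)$, and $U_r\approx U_r'$ for some $\cF_{k_{r+1},k}$-measurable $U_r'$. The latter is independent of $W_{k_{r+1}}$. Hence
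\[
\E[W_{k_r}^zU_r]=a_{k_{r+1}}\E U_r+\E[W_{k_{r+1}}^zU_{r+1}]+O(k^{-N}).
\]
Start from $\E[W_l^zU]=\E[W_{k_0}^zU_0]$ and iterate. By \eqref{apriori}, the remainder is $O(k^{-N})$ after a bounded number of steps.
\end{proof}

\subsection{Final step}
\begin{proof}[Proof of Proposition \ref{prop:rec}]
Let $Y=W_k/W_{k-1}-1$ and $\zeta=\sum_{j=k-m}^{k-2}\eta_{j,k}=\cO(k^{-1})$. By \eqref{renewal} and Lemmas \ref{lem:coef} and \ref{lem:memory}, $Y=\xi_k+\zeta+\cO(k^{-3/2})$. We apply Taylor's formula on $\{|Y|\le\frac12\}$ and \eqref{apriori} on the complement. This gives
\[
(1+Y)^z=1+zY+\tbinom z2(\xi_k^2+2\xi_k\zeta)+\tbinom z3\xi_k^3+U,\qquad U=\cO(k^{-2})\text{ local}.
\]
Multiply by $W_{k-1}^z$ and take expectations. The term in $Y$ vanishes by the martingale property. The terms in $\xi_k^2$ and $\xi_k^3$ factorise, and Lemma \ref{lem:coef} evaluates them. Finally, $\xi_k\eta_{j,k}$ is centred and independent of $W_j$, so
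\[
\E[W_{k-1}^z\xi_k\zeta]=\E[W_{k-1}^z\tilde U],\qquad \tilde U:=\sum_{j=k-m}^{k-2}\xi_k\eta_{j,k}\big(1-(W_j/W_{k-1})^z\big).
\]
The variable $\tilde U$ is local and $\cO(k^{-2})$. Lemma \ref{lem:dec}, applied to $U$ and $\tilde U$, gives \eqref{rec}.

We turn to \eqref{last}. The function $f=\varphi_\eps/p_{t_k}$ has mean one and is bounded by $ec_1$. The variable $X=T_{t_k,t+t_k}(f,1)$ has the law of $X_\eps$. Let $X'=T_{t_k,t}(f,1)$. Both satisfy \eqref{apriori}, by the same proof. By Lemma \ref{lem:product}, $X'$ is a conditional expectation of $X$. So, as in \eqref{second},
\[
\E(X-X')^2=\E X^2-\E X'^2\le C\int_t^{t+t_k}\!\!\int_{t_k}^b\frac{G_\theta(b-a)}a\,\dd a\,\dd b\le Cke^{-k}.
\]
Interpolation gives $X\approx X'$, and hence $X^z\approx X'^z$. By \eqref{renewal0},
\[
X'/W_k-1\approx\sum_{j=k-m}^{k-1}K_{j,k}(f-1)\,W_j/W_k=\cO(k^{-1/2}).
\]
Taylor's formula and Lemma \ref{lem:memory} then give
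\[
(X'/W_k)^z=1+z\sum_{j=k-m}^{k-1}K_{j,k}(f-1)(W_j/W_k)^z+U,\qquad U=\cO(k^{-1})\text{ local}.
\]
Multiply by $W_k^z$. Each $W_j^zK_{j,k}(f-1)$ has mean zero, so Lemma \ref{lem:dec} gives \eqref{last}.
\end{proof}

\section{The ground state energy}\label{sec:energy}

Let $\cR^0_\lambda=(\lambda-\Delta/4)^{-1}$ and $S=(S_\alpha)_\alpha$. For $\lambda>e^{\theta-\gamma}$, the Laplace transform of \eqref{diag} is
\begin{equation}\label{res}
\cR_\lambda:=\int_0^\infty e^{-\lambda\tau}Q_\tau\,\dd\tau=\cR^0_\lambda+\cR^0_\lambda S^*\sum_{n\ge0}(\mathsf J_\lambda A_\lambda)^n\mathsf J_\lambda S\cR^0_\lambda .
\end{equation}
Here $A_\lambda=(\ind_{\alpha\ne\alpha'}S_\alpha\cR^0_\lambda S_{\alpha'}^*)$ acts on $\bigoplus_\alpha L^2(\R^{2h-2})$. The operator $\mathsf J_\lambda$ is diagonal. In the Fourier variables $q=(q_1,\dots,q_h)$, its entry at $\alpha=\{i,j\}$ multiplies by
\[
\frac{2\pi}{\log(\lambda+\omega_\alpha)-\theta+\gamma},\qquad\omega_\alpha=\tfrac18|q_i+q_j|^2+\tfrac14\sum_{l\notin\alpha}|q_l|^2 .
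\]
All kernels in \eqref{res} are non-negative, both in space and in Fourier variables. So \eqref{res} holds, possibly with infinite value, when tested on functions that are non-negative in either sense. With the unitary Fourier transform,
\[
\widehat{S_\alpha\psi}=\frac1{2\pi}\int\hat\psi\,\dd q_j\quad\text{at fixed $q_i+q_j$ and $(q_l)_{l\notin\alpha}$}.
\]
Cauchy--Schwarz then gives $\|S\cR^0_\lambda\|^2\le Ch^2/\lambda$.

\begin{proposition}\label{prop:A}
For all $\lambda\ge0$ and $h\ge2$ we have $\|A_\lambda\|\le2\GN h+Ch^{19/20}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
If $\log\lambda-\theta+\gamma>2\pi\|A_\lambda\|$, then \eqref{res} converges in norm, and $\lambda\ge\lambda_h$ by the spectral theorem. Hence
\begin{equation}\label{lamup}
\log\lambda_h\le\kappa h+Ch^{19/20}.
\end{equation}

For the converse we use a product trial state, as in \cite{Raj99,LW26}. Fix a small $\eta>0$. Choose $\phi_0$ with $\|\phi_0\|_2=1$ and $\|\phi_0\|_4^4\ge(\GN-\eta)\|\nabla\phi_0\|_2^2$, such that $\hat\phi_0$ is non-negative and compactly supported. This is possible because replacing $\hat\phi_0$ by $|\hat\phi_0|$ does not decrease $\|\phi_0\|_4$. In the rest of this proof constants may depend on $\eta$. Put
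\[
\log\lambda=4\pi(\GN-2\eta)h,\qquad\phi=\sqrt\lambda\,\phi_0(\sqrt\lambda\,\cdot),\qquad\psi=\phi^{\otimes h},\qquad\xi=S\psi .
\]
Then $\|\xi\|^2=\binom h2\lambda\|\phi_0\|_4^4$. Let $B$ be a ball of radius $C\sqrt\lambda$ that supports $\hat\phi$, and let $\chi$ be the Fourier multiplier $\ind_{B^h}$. By positivity, and then by Cauchy--Schwarz against $\psi$,
\begin{align*}
\langle\xi,A_\lambda\xi\rangle&\ge\|(\cR^0_\lambda)^{1/2}\chi S^*\xi\|^2-\sum_\alpha\|(\cR^0_\lambda)^{1/2}\chi S_\alpha^*\xi_\alpha\|^2\\
&\ge\frac{\|\xi\|^4}{\lambda(1+\frac h4\|\nabla\phi_0\|_2^2)}-C\|\xi\|^2\ge\big(2(\GN-\eta)h-C\big)\|\xi\|^2 .
\end{align*}
On the support of $\hat\xi$ we have $\omega_\alpha\le Ch\lambda$, so $\mathsf J_\lambda=(1+o(1))2\pi/\log\lambda$ there. Let $\zeta=\mathsf J_\lambda^{1/2}\xi$ and $\mathsf T=\mathsf J_\lambda^{1/2}A_\lambda\mathsf J_\lambda^{1/2}$. For large $h$ we get $\langle\zeta,\mathsf T\zeta\rangle\ge\|\zeta\|^2$. By Jensen's inequality, $\langle\zeta,\mathsf T^{2n}\zeta\rangle\ge\|\zeta\|^2$ for all $n$. So \eqref{res} diverges when tested on $(\lambda-\Delta/4)\psi$, and $\lambda_h\ge\lambda$.
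\end{proof}

The trial state is symmetric, so the theorem also holds for the bosonic restriction of $Q$.

It remains to prove Proposition \ref{prop:A}. The sharp constant comes from the next lemma. The idea of treating the other particles as an external potential goes back to \cite{LL69,LY87}.

\begin{lemma}\label{lem:mf}
Let $\cV=\sum_{i<j}p_\tau(x_i-x_j)$. As quadratic forms on $L^2(\R^{2h})$,
\[
\cV\le\frac{\GN h}2(-\Delta)+\frac h{2\pi\tau}.
\]
\end{lemma}

\begin{proof}
Fix $(x_j)_{j\ne i}$ and put $U=\sum_{j\ne i}p_\tau(\cdot-x_j)$. Since $e^{-\tau|y|^2/2}\le e^{-\tau|y|^2/4}$, Plancherel's theorem gives
\[
\|U\|_2^2\le\sum_{j,l\ne i}p_\tau(x_j-x_l)\le2\cV+\frac h{\pi\tau}.
\]
For $\phi\in H^1(\R^2)$, the Gagliardo--Nirenberg inequality gives
\[
\int U|\phi|^2\le\GN^{1/2}\|U\|_2\|\phi\|_2\|\nabla\phi\|_2\le\frac{\GN h}2\|\nabla\phi\|_2^2+\frac{\|U\|_2^2}{2h}\|\phi\|_2^2 .
\]
Apply this in the variable $x_i$ and sum over $i$. We obtain $2\cV\le\frac{\GN h}2(-\Delta)+\cV+\frac h{2\pi\tau}$.
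\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
By positivity it suffices to bound
\[
\langle\xi,A_0\xi\rangle=\frac1{\pi^2}\sum_{\alpha\ne\alpha'}\int_{\R^{2h}}\frac{\hat\xi_\alpha\hat\xi_{\alpha'}}{|q|^2}\,\dd q
\]
when $\hat\xi\ge0$ and $\|\xi\|=1$. Here $\hat\xi_{\{i,j\}}$ is a function of $q_i+q_j$ and $(q_l)_{l\ne i,j}$. Put $\sigma=\frac18h^{-1/10}$. Call $\{i,j\}$ \emph{slow} at $q$ if $|q_i|^2$ and $|q_j|^2$ are at most $\sigma|q|^2$, and \emph{fast} otherwise. Let $\chi_\alpha(q)$ be the indicator that $\alpha$ is slow. We also write $E=\sum_{l\notin\alpha}|q_l|^2$.

\smallskip\emph{Terms with a fast pair.} We use a Schur test, as in \cite{DFT94}, with the weights $w_{\{i,j\}}=(|q_i||q_j|)^{4/5}$. Fix $\alpha=\{i,j\}$ and the arguments of $\hat\xi_\alpha$. By H\"older's inequality, $\sum_{l\notin\alpha}|q_l|^{4/5}\le h^{3/5}E^{2/5}$. By scaling, and by the inequality $2(|q_i||q_j|)^{-4/5}\le|q_i|^{-8/5}+|q_j|^{-8/5}$,
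\[
\int\frac{\dd q_j}{|q_j|^{4/5}|q|^2}\le CE^{-2/5},\qquad\int\frac{\dd q_j}{w_\alpha|q|^2}\le CE^{-4/5}.
\]
Consider the sum over $\alpha'\ne\alpha$ of $\int w_{\alpha'}w_\alpha^{-1}|q|^{-2}\dd q_j$. The pairs that meet $\alpha$ contribute at most $Ch^{3/5}$. The pairs disjoint from $\alpha$ contribute at most $Ch^{6/5}$.

A fast pair disjoint from $\alpha$ contains one of the at most $1/\sigma$ indices $l\notin\alpha$ with $|q_l|^2>\sigma E$. So the sum restricted to fast $\alpha'$ is at most $C\sigma^{-1}h^{3/5}$. By Cauchy--Schwarz,
\[
\sum_{\alpha\ne\alpha'}\int(1-\chi_{\alpha'})\frac{\hat\xi_\alpha\hat\xi_{\alpha'}}{|q|^2}\le C\big(\sigma^{-1}h^{3/5}\cdot h^{6/5}\big)^{1/2}\le Ch^{19/20}.
\]

\emph{Terms with two slow pairs.} After adding the terms $\alpha=\alpha'$, these sum to $4\|\,|q|^{-1}\sum_\alpha\chi_\alpha S_\alpha^*\xi_\alpha\|^2$. By duality, this is at most four times the supremum of $\sum_\alpha\|S_\alpha\chi_\alpha\psi\|^2$ over $\hat\psi\ge0$ with $\|\nabla\psi\|_2=1$. We have
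\[
\|S_\alpha\chi_\alpha\psi\|^2=\frac1{4\pi^2}\iint(\chi_\alpha\hat\psi)(q)\,(\chi_\alpha\hat\psi)(q')\,\dd q\,\dd y,
\]
where $q'$ is obtained from $q$ by replacing $(q_i,q_j)$ with $(q_i+y,q_j-y)$. On the support of the integrand, $|q|^2$ and $|q'|^2$ both lie in $[E,E/(1-2\sigma)]$. Define $\hat\psi_u=\hat\psi\,\ind_{\{u\le\log|q|^2\le u+1\}}$. On that support,
\[
\int_\R\hat\psi_u(q)\hat\psi_u(q')\,\dd u\ge(1-4\sigma)\hat\psi(q)\hat\psi(q').
\]
If moreover $\hat\psi_u(q)\hat\psi_u(q')\ne0$, then $|y|^2\le4\sigma e^{u+1}$. With $\tau_u=\sigma^{-1/2}e^{-u}$, this gives $e^{-\tau_u|y|^2/4}\ge e^{-e\sqrt\sigma}$. We insert this Gaussian, which is the Fourier multiplier of $p_{\tau_u}$, and drop $\chi_\alpha$. Lemma \ref{lem:mf} then yields
\begin{align*}
\sum_\alpha\|S_\alpha\chi_\alpha\psi\|^2&\le(1+C\sqrt\sigma)\int_\R\Big\langle\psi_u,\sum_{i<j}p_{\tau_u}(x_i-x_j)\psi_u\Big\rangle\dd u\\
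&\le(1+C\sqrt\sigma)\int_\R\Big(\frac{\GN h}2\|\nabla\psi_u\|_2^2+h\sqrt\sigma\,e^u\|\psi_u\|_2^2\Big)\dd u .
\end{align*}
Now $e^u\|\psi_u\|_2^2\le\|\nabla\psi_u\|_2^2$ and $\int\|\nabla\psi_u\|_2^2\,\dd u=1$. So the slow terms contribute at most $2\GN h+C\sqrt\sigma h$, and $\sqrt\sigma h\le h^{19/20}$.
\end{proof}

\section{Upper bound}\label{sec:upper}

We first reduce both halves of Theorem \ref{thm:unif} to Gaussian test functions. Let
\[
M(s,\tau):=\E[Z_{0,\tau}(p_s,1)^h]=\langle1,Q_\tau1\rangle_{H_s}.
\]
By Jensen's inequality and stationarity, convolving the test function with a probability density can only decrease the $h$-th moment. Also, $p_s\le(s'/s)p_{s'}$ for $s\le s'$. Hence
\[
(s/s')^hM(s,\tau)\le M(s',\tau)\le M(s,\tau).
\]
Since $\varphi\le c_1p_{c_2}$ and $\varphi*p_1\ge cp_{1/2}$, it follows that $\log\E X_\eps^h=\log M(\eps^2,t)+O(h)$.

Let $s_0=e^{-Dh^2}<t$, with $D$ a large constant. Replacing $\eps^2$ by $s=\eps^2s_0^2$ changes $\log M$ by $O(h^3)$, and $\log\log\frac1s=\log L+O(\log h)$. It therefore suffices to prove that
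\begin{equation}\label{goal}
\log M(s,t)=\tbinom h2\log\log\tfrac1s+\lambda_ht+O(h^3)\qquad\text{for }s\le s_0^2 .
\end{equation}
We write $\tau=t+s-s_0$. The upper bound rests on the following estimate.

\begin{proposition}\label{prop:unif}
For $0<s<u\le2t$ we have $\|Q_{u-s}\|_{H_u\to H_s}\le\exp(e^{Ch})(u/s)^{Ch}$. If $u\le s_0$, then $\|Q_{u-s}\|_{H_u\to H_s}\le e^{Ch^3}(\log\frac1s)^{\binom h2}$.
\end{proposition}

\begin{proof}[Proof of the upper bound in \eqref{goal}]
We have $M(s,t)\le\|Q_{s_0-s}\|_{H_{s_0}\to H_s}\|Q_\tau1\|_{H_{s_0}}$, and the second estimate of the proposition controls the first factor. Let $\mathcal B\subset\R^{2h}$ be the centred ball of radius $e^{C'h}$. Then
\[
\|Q_\tau\ind_{\mathcal B}\|_{H_{s_0}}\le s_0^{-h/2}e^{\lambda_h\tau}|\mathcal B|^{1/2}\le e^{\lambda_ht+Ch^3},
\]
where $\lambda_h\ge0$ because $Q\ge P$. On the other hand, $\|\ind_{\mathcal B^c}\|^2_{H_{t+s}}\le2^h\exp(-e^{2C'h}/4t)$. For large $C'$, the first estimate of the proposition thus gives $\|Q_\tau\ind_{\mathcal B^c}\|_{H_{s_0}}\le1$.
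\end{proof}

To prove the proposition we construct a supersolution for the operator $\mathcal L$ of (F3). A product of two-body factors creates three-body error terms. We absorb these with a superharmonic three-body factor, an idea related to the many-particle Hardy inequalities of \cite{HHLT08}.

\begin{lemma}\label{lem:super}
There are constants $D_0,C$ with the following property. If $\Lambda:=\log\frac1R\ge D_0h$ and $\delta<R/10$, there is a smooth $F>0$, with $\log F$ and its derivatives bounded, such that
\[
\frac{\mathcal LF}F\le\frac{Ch^3}{R^2},\qquad-\frac{x\cdot\nabla F}F\le\frac1\Lambda\binom h2+\frac{Ch^3}{\Lambda^2}.
\]
\end{lemma}

\begin{proof}
\emph{The two-body factor.} Let $f$ be the radial solution of $\Delta f+Vf=0$ with $f(0)=1$, and put $\mu(r)=-rf'/f$. Then $r\mu'=\mu^2+r^2V$ and $\mu(0)=0$, so $\mu$ increases. For $r\le\delta$ this equation gives $\mu(r)\le C\beta_\delta^2r^2/\delta^2$, and then $\mu(\delta)=\beta_\delta^2/2\pi+O(\beta_\delta^4)$. For $r\ge\delta$ it gives $(1/\mu)'=-1/r$. Thus
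\[
1/\mu(r)=\log\tfrac1r+O(1)\qquad(\delta\le r\le2R).
\]
Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define a radial function $v$ on $\R^2$ and a function $w$ on $(0,\infty)$, both vanishing for $r\ge2R$, by
\[
v'(r)=-\chi(r/R)\frac{\mu(r)}r,\qquad w'(r)=-\frac{\chi(r/R)}{r\log^2r}.
\]
Put $\ell(r)=\log\frac1{r\wedge R}\ge\Lambda$, $\omega(r)=(r\ell(r))^{-2}$ and $\langle y\rangle=(\delta^2+|y|^2)^{1/2}$. The expression $\Delta v+|\nabla v|^2+V$ vanishes for $r\le R$, and is at most $CR^{-2}$ elsewhere. Moreover
\begin{equation}\label{der}
\langle y\rangle|\nabla v(y)|+\langle y\rangle^2|\nabla^2v(y)|\le\frac C{\ell(\langle y\rangle)},\qquad\frac{|w'(r)|}r+|w''(r)|\le C\omega(r).
\end{equation}

\emph{The ansatz.} Write $x_{ij}=x_i-x_j$ and $\varrho_{ijk}^2=\delta^2+|x_{ij}|^2+|x_{jk}|^2+|x_{ik}|^2$. Put
\[
U_2=\sum_{i<j}v(x_{ij}),\qquad U_3=\sum_{i<j<k}w(\varrho_{ijk}),\qquad\Omega=\sum_{i<j<k}\omega(\varrho_{ijk}),\qquad F=e^{U_2+bU_3},
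\]
with a constant $b\ge1$ to be chosen. Then
\[
\frac{4\mathcal LF}F=2\sum_{i<j}(\Delta v+|\nabla v|^2+V)(x_{ij})+2\sum_{i<j<k}\Theta_{ijk}+b\Delta U_3+2b\nabla U_2\cdot\nabla U_3+b^2|\nabla U_3|^2,
\]
where
\[
\Theta_{ijk}=\nabla v(x_{ij})\cdot\big(\nabla v(x_{ik})-\nabla v(x_{jk})\big)+\nabla v(x_{ik})\cdot\nabla v(x_{jk})
\]
is symmetric in $i,j,k$. The first sum is at most $Ch^2R^{-2}$. We bound the other four terms.

(i) Let $x_{ij}$ be the shortest side of the triangle, and $\varrho=\varrho_{ijk}$. Then $\langle x_{ik}\rangle$ and $\langle x_{jk}\rangle$ lie in $[\varrho/4,\varrho]$, and
\[
|\nabla v(x_{ik})-\nabla v(x_{jk})|\le\frac{C|x_{ij}|}{\varrho^2\ell(\varrho)}.
\]
This follows from the Hessian bound in \eqref{der} if $|x_{ij}|\le\varrho/10$, and from the gradient bound otherwise. Also $|x_{ij}||\nabla v(x_{ij})|\le C/\ell(\varrho)$, since $\ell$ is non-increasing. Hence $|\Theta_{ijk}|\le C\omega(\varrho)$.

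(ii) Direct computation gives $\Delta\varrho^2=24$ and $|\nabla\varrho^2|^2\le12\varrho^2$. So $\Delta\log\varrho\ge6\varrho^{-2}$. For $\varrho<R$, the function $w$ is concave in $\log\varrho$ with slope $-\ell(\varrho)^{-2}$, so $\Delta w(\varrho)\le-6\omega(\varrho)$. For $\varrho\ge R$ we use \eqref{der}. Altogether, $\Delta U_3\le-6\Omega+Ch^3R^{-2}$.

(iii) We have $\nabla U_2\cdot\nabla U_3=\sum_{i<j}\nabla v(x_{ij})\cdot(\nabla_i-\nabla_j)U_3$. For triples that contain both indices,
\[
|(\nabla_i-\nabla_j)w(\varrho_{ijk})|=3|x_{ij}|\,|w'(\varrho_{ijk})|/\varrho_{ijk}\le C|x_{ij}|\,\omega(\varrho_{ijk}).
\]
For $k,l\notin\{i,j\}$,
\[
|\nabla_iw(\varrho_{ikl})-\nabla_jw(\varrho_{jkl})|\le C|x_{ij}|\big(\omega(\varrho_{ikl})+\omega(\varrho_{jkl})\big).
\]
This follows from the mean value theorem if $|x_{ij}|\le\frac1{10}\max(\varrho_{ikl},\varrho_{jkl})$, and from the bound on $w'$ otherwise. Since $|x_{ij}||\nabla v(x_{ij})|\le C/\Lambda$, we get $|\nabla U_2\cdot\nabla U_3|\le Ch\Lambda^{-1}\Omega$.

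(iv) By Cauchy--Schwarz, $|\nabla U_3|^2\le Ch^2\sum|w'(\varrho_{ijk})|^2\le Ch^2\Lambda^{-2}\Omega$.

Collecting the terms,
\[
\frac{4\mathcal LF}F\le\Big(C-6b+\frac{Cbh}\Lambda+\frac{Cb^2h^2}{\Lambda^2}\Big)\Omega+Cbh^3R^{-2}.
\]
Choosing $b$ large, and then $D_0$ large, makes the bracket negative. This proves the first bound. The second follows from $-x\cdot\nabla U_2\le\binom h2\mu(2R)$ and $-x\cdot\nabla U_3\le h^3/\log^2(2R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unif}]
Let $g\in C_c^\infty$ and $g_a=e^{(u-a)\mathcal L}g$. Since $\partial_a\bp_a=\frac14\Delta\bp_a$,
\[
-\frac12\frac{\dd}{\dd a}\|g_a\|_{H_a}^2=\int\Big(\frac12\sum_{i<j}V(x_{ij})g_a^2-\frac14|\nabla g_a|^2\Big)\bp_a .
\]
Use $|\nabla g_a|^2\ge\nabla F\cdot\nabla(g_a^2/F)$ and integrate by parts, noting that $\nabla\log\bp_a=-2x/a$. By Lemma \ref{lem:super}, for every $R\le e^{-D_0h}$ and small $\delta$,
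\[
-\frac{\dd}{\dd a}\log\|g_a\|_{H_a}\le\sup_x\frac{\mathcal LF-\frac1{2a}x\cdot\nabla F}F\le\frac{Ch^3}{R^2}+\frac1{2a}\Big(\frac1\Lambda\binom h2+\frac{Ch^3}{\Lambda^2}\Big).
\]
With $R=e^{-D_0h}$, the right side is at most $e^{Ch}+Ch/a$. If $a\le s_0$ we may instead take $R=\sqrt a\log\frac1a$. The right side is then at most
\[
\frac1a\Big(\binom h2\Big(\log\frac1a\Big)^{-1}+Ch^3\Big(\log\frac1a\Big)^{-3/2}\Big).
\]
Integrate over $a\in[s,u]$, and let $\delta\to0$ using (F3).
\end{proof}

\section{Lower bound}\label{sec:lower}

The next lemma produces the term $\lambda_ht$ in \eqref{goal}.

\begin{lemma}\label{lem:spec}
If $D$ is large, then $M(s_0,\tau)\ge c\,e^{(\lambda_h-1)\tau}$ for all $\tau>0$.
\end{lemma}

\begin{proof}
Take $\lambda=1/s_0=e^{Dh^2}$, which exceeds $\lambda_h$ by \eqref{lamup}. Then $\|\mathsf J_\lambda\|\le C/(Dh^2)$. By \eqref{res}, Proposition \ref{prop:A} and the bound on $S\cR_\lambda^0$, we have $\lambda\|\cR_\lambda-\cR^0_\lambda\|\le C/D\le\frac14$.

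Let $\psi$ be a unit vector in the spectral subspace $[\lambda_h-1,\lambda_h]$ of the generator of $Q$. Then $\langle\psi,\lambda\cR_\lambda\psi\rangle\ge\frac\lambda{\lambda+1}\ge0.9$, and so $\langle\psi,\lambda\cR^0_\lambda\psi\rangle\ge0.65$. It follows that $|\hat\psi|^2$ has mass at least $0.3$ on $\{|q|^2\le4\lambda\}$. Hence $\|P_{s_0}\psi\|_2^2\ge c$. The spectral subspace is invariant under $Q$, so
\[
\|P_{s_0}Q_\tau P_{s_0}\|=\|P_{s_0}Q_{\tau/2}\|^2\ge c\,e^{(\lambda_h-1)\tau}.
\]
The operator on the left has a symmetric non-negative kernel, so its norm is at most its largest row integral. By H\"older's inequality and stationarity, that integral is
\[
\sup_x\E\prod_{i=1}^hZ_{0,\tau}(p_{s_0}(\cdot-x_i),1)\le M(s_0,\tau).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{goal}]
Let $B=(B^1,\dots,B^h)$ be independent Brownian motions from $0$ with marginals $p_a$, and let $\mathcal B\subset\R^{2h}$ be a centred ball. By the Feynman--Kac formula,
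\[
\langle1,e^{t\mathcal L}\ind_{\mathcal B}\rangle_{H_s}=\mathbf E\Big[\exp\Big(\frac12\sum_{i<j}\int_s^{t+s}V(B^i_a-B^j_a)\,\dd a\Big)\ind_{\mathcal B}(B_{t+s})\Big].
\]
Split the integrand into one factor for the time interval $[s_0,t+s]$, which includes the indicator, and one factor for each pair on $[s,s_0]$. Expand the exponentials, and write $V$ as a mixture of indicators of centred discs. This shows that each factor is a positive mixture of indicators of symmetric convex sets.

The Gaussian correlation inequality \cite{Roy14} states that $\mathbf P(A\cap A')\ge\mathbf P(A)\mathbf P(A')$ for such sets. So the expectation is at least the product of the expectations of the factors, as in \cite{CSZ23b}. Let $\delta\to0$ using (F3), after truncating the pair factors in the same way, and then let the balls grow. We obtain
\[
M(s,t)\ge M(s_0,\tau)\;\E\big[Z_{s,s_0}(p_s,1)^2\big]^{\binom h2},\qquad\tau=t+s-s_0 .
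\]
By \eqref{second} and \eqref{G}, and since $s\le s_0^2$,
\[
\E\big[Z_{s,s_0}(p_s,1)^2\big]\ge\log\frac{s_0}{2s}\int_0^{s_0/2}G_\theta\ge\frac c{h^2}\log\frac1s .
\]
Since $\lambda_hs_0\le1$, Lemma \ref{lem:spec} gives $M(s_0,\tau)\ge c\,e^{\lambda_ht}$. This proves \eqref{goal}, and with it Theorem \ref{thm:unif}.
\end{proof}

\end{document}
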